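# Every homotopy fifteen-sphere has a metric of positive sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all 16256 oriented homotopy 15-spheres admit metrics of strictly positive sectional curvature. The best previous result realized 1017 of them. In every dimension $n\ge7$, the gluing maps that preserve the path component of the round metric among positively curved metrics define a subgroup of $\Theta_n$, and every sphere in this subgroup is positively curved. A construction with $G_2$ symmetry shows that in dimension 15 the subgroup contains the octonionic plumbing sphere.

## 1. Introduction

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres. We have $\Theta_{15}\cong\mathbb Z/8128\oplus\mathbb Z/2$ [KM, B].

### Previous results

He, Liu and Yau [HLY1] constructed positively curved metrics on all homotopy 7-spheres, using two disks and an action of $S^3$. Their method has been extended to all homotopy spheres of dimensions 8 and 13, and to those of dimensions 9 and 10 with vanishing $\alpha$-invariant [G1, CDNZ, HLY2, CDN]. It also gives examples in dimension 11 [DHZ] and in infinitely many dimensions $4k+3$ [G2].

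In dimension 15, Chen, Deng and Zhang [CDZ] obtained 1016 oriented classes, which give 508 unoriented exotic spheres. Their Eells–Kuiper invariants are the multiples of $1/1016=8/8128$. Liu, Liu and Yau [LLY] strengthened the conclusion to strongly positive curvature and added a class that bounds no parallelizable manifold. Their count of 1017 oriented classes is the best that I know of.

### New results

**Theorem A.** *Every smooth homotopy 15-sphere admits a smooth Riemannian metric of strictly positive sectional curvature.*

This covers 16256 oriented classes, or 8129 unoriented exotic spheres. It includes the exotic Brieskorn 15-spheres and Shimada's exotic $S^7$-bundles over $S^8$.

For an orientation-preserving diffeomorphism $f$ of $S^{n-1}$, put $\Sigma_f=D^n\cup_fD^n$. Let $g_\circ$ be the round metric. Let $\Theta_n^+$ consist of the classes $\Sigma_f$ for which $g_\circ$ and $f^*g_\circ$ are joined by a smooth path of positively curved metrics.

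**Theorem B.** *For $n\ge7$, the set $\Theta_n^+$ is a subgroup of $\Theta_n$, and each of its elements admits positive sectional curvature.*

**Theorem C.** *The group $\Theta_{15}^+$ contains a sphere with Eells–Kuiper invariant $\pm1/8128$.*

### Topological inputs

Given $f_1:S^p\to SO(q+1)$ and $f_2:S^q\to SO(p+1)$, let $M(f_1,f_2)$ be obtained by gluing $D^{p+1}\times S^q$ to $S^p\times D^{q+1}$ by the composite of the two associated twists. It bounds the plumbing of the corresponding disk bundles [M]. This defines the bilinear pairing
$$\sigma_{p,q}:\pi_pSO(q)\otimes\pi_qSO(p)\to\Theta_{p+q+1}.$$
Besides the order of $\Theta_{15}$, we use three facts.

* **(T1)** [EK] The invariant $\mu:\Theta_{15}\to\mathbb Q/\mathbb Z$ is a homomorphism. For a 7-connected filling $W$, it equals $p_2^2[W]/2340864-\operatorname{sign}(W)/65024$.
* **(T2)** [Sh] The 8-plane bundle over $S^8$ clutched by octonionic conjugation $S^7\to SO(7)$ has Euler class zero and $p_2=\pm12$.
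* **(T3)** The image of $\sigma_{11,3}$ contains a nonzero element with $\mu=0$. The class is due to Wang; see [LLY, Corollary 1.2 and the paragraph following it].

Section 4 shows that $\operatorname{im}\sigma_{11,3}\subset\Theta_{15}^+$. Together with Theorem C, this shows that $\mu|_{\Theta^+_{15}}$ has a nontrivial kernel and an image of order at least 8128. Hence $\Theta_{15}^+=\Theta_{15}$, and Theorem A follows from Theorem B.

### The idea of Theorem C

We collapse the orbits of $G_2$ on $S^{14}\subset\mathbb R\oplus\mathbb R^7\oplus\mathbb R^7$. As in [HLY1], the orbit size is made concave near one pole, and the other half of the sphere is made long and thin.

Because $G_2$ has rank two, the gradient of the orbit size produces negative curvature on planes tangent to maximal tori. We overcome this by also shrinking the fibres $S^6\times S^6$ and using an indefinite $G_2$-invariant tensor on them. Along a path of such metrics, the fibres acquire one extra circle symmetry along a closed curve of parameters, and another along a second curve linking the first. Twisting by these two circle actions produces the plumbing.

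Actions of $G_2$ on exotic 15-spheres go back to Davis [D]. They were used for almost nonnegative curvature in [SW].

Throughout, $R(U,V)=\langle R(U,V)V,U\rangle$, and $c,C$ denote positive constants. A *cometric* is a metric on covectors.

## 2. Proof of Theorem B

The argument is a sectional-curvature version of "isotopy implies concordance" [GL]. It uses a slowly varying cross-section, as in [CN].

Composition of gluing maps represents connected sum. Paths for $f_1$ and $f_2$ join $f_2^*f_1^*g_\circ$ to $f_2^*g_\circ$ and then to $g_\circ$. Since $\Theta_n$ is finite, $\Theta_n^+$ is a subgroup.

Let $h_\theta$, $0\le\theta\le1$, be a positively curved path from $g_\circ$ to $f^*g_\circ$, constant near its ends. On $[1,e^{1/a}]\times S^{n-1}$ consider
$$d\rho^2+H,\qquad H=\varepsilon^2\rho\,h_{a\log\rho}.$$
In $H$-orthonormal frames,
$$H'=(1+O(a))/\rho,\qquad H''=O(a)/\rho^2,\qquad \nabla^HH'=O\big(a/(\varepsilon\rho^{3/2})\big).$$
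A simple bivector has the form $\partial_\rho\wedge A+B$ with $B$ simple. By the radial, Codazzi and Gauss equations, its curvature numerator is at least
$$\Big(\frac14-Ca\Big)\frac{|A|^2}{\rho^2}-Ca\frac{|A||B|}{\varepsilon\rho^{3/2}}+(c-C\varepsilon^2)\frac{|B|^2}{\varepsilon^2\rho}.$$
This is positive when $a$ and $\varepsilon$ are small.

Extend $\varepsilon\sqrt\rho$ to a function with negative second derivative that closes up at both ends like the profile of a round sphere. The two added disks are rotationally symmetric and positively curved. The resulting manifold is $\Sigma_f$. ∎

We use the definition of $\Theta_n^+$ in the following equivalent form. Suppose a bundle over an interval has positively curved fibres and is identified with the round $S^{n-1}$ near both ends. Then capping its ends with disks gives an element of $\Theta_n^+$.

## 3. Infinite Cheeger deformation

Let a compact group $G$ with a bi-invariant metric act isometrically on $(M,g)$. Write $Z^*$ for the action field of $Z\in\mathfrak g$. Define the moment of a covector by $\langle m(\alpha),Z\rangle=\alpha(Z^*)$, and put
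$$T(\alpha,\beta)=\langle m(\alpha),m(\beta)\rangle.$$
The Cheeger deformation [C] is $g_N^{-1}=g^{-1}+NT$. Let $\kappa_N(\alpha,\beta)$ be the curvature numerator of $g_N$ on the $g_N$-duals of $\alpha,\beta$.

Let $U,V$ be their $g$-duals, and put $u=m(\alpha)$, $v=m(\beta)$. O'Neill's formula for $M\times G\to M$ gives Müter's formula (see [Z]):
$$\kappa_N=\kappa_0+\frac{N^3}4|[u,v]|^2+3\max_{Z\ne0}\frac{\big(\langle\nabla_UZ^*,V\rangle\pm\frac N2\langle Z,[u,v]\rangle\big)^2}{|Z^*|^2+|Z|^2/N}.$$
Since $g_{N+N'}$ is a Cheeger deformation of $g_N$, the numbers $\kappa_N$ are nondecreasing in $N$. Put $\kappa=\lim\kappa_N$. If $[u,v]\neq0$ then $\kappa=\infty$. Otherwise, with $0/0=0$,
$$\kappa=\kappa_0+3\sup_Z\frac{\langle\nabla_UZ^*,V\rangle^2}{|Z^*|^2}.\tag{3.1}$$

Call a pair *critical* if $[u,v]=0$ and $\langle Z\cdot U,V\rangle=0$ for every $Z$ in the isotropy algebra. All other pairs have $\kappa=\infty$. Monotonicity and compactness give the following criterion.

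**Lemma 3.1.** *If $\kappa>0$ on all independent critical pairs over a compact set, then $g_N$ is positively curved there for all large $N$. This holds uniformly in compact families, and the hypothesis is $C^2$-open among invariant metrics.*

Adding a constant multiple of $T$ does not change $\kappa$. We therefore allow cometrics that become positive definite only after such an addition.

**Lemma 3.2.** *Let $(M,g)$ be an invariant hypersurface with $\mathrm{II}>0$ in a Riemannian $G$-manifold $W$, and let $f$ be an invariant function on $M$. Suppose that at some point*
$$|m(U^\flat)|^2\le\Lambda\,\mathrm{II}(U,U)\ \text{ for all }U,\qquad \operatorname{Hess}f\ge-\mathrm{II}/(2\Lambda).$$
*For covectors whose $g$-duals $U,V$ are $\mathrm{II}$-orthonormal, the cometric $g^{-1}+fT$ then satisfies*
$$\kappa\ge\tfrac12+R_W(U,V)-\tfrac14|\nabla f|^2|u\wedge v|^2.$$

*Proof.* The cometric $g^{-1}+(N+f)T$ is the quotient of the warped product $M\times_\rho G$ with $\rho^{-2}=N+f$. The horizontal lifts are $(U,-u/\rho^2)$ and $(V,-v/\rho^2)$. Discard the curvature of $G$ and the O'Neill term, and let $N\to\infty$ in the warped product formula. With $\Xi=U\otimes v-V\otimes u$, this gives
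$$\kappa\ge R_g(U,V)+\tfrac12(\operatorname{Hess}f\otimes\langle\,,\rangle)(\Xi,\Xi)-\tfrac14|\nabla f|^2|u\wedge v|^2.$$
The Gauss equation gives $R_g=1+R_W$. The Hessian term is at least $-(|u|^2+|v|^2)/(4\Lambda)\ge-\frac12$. ∎

Now consider the principal part of $M$, with isotropy group $H$ and quotient $X$. An invariant cometric consists of a metric on $X$, a connection with curvature $\Omega$, and an $H$-invariant form $S$ on $\mathfrak h^\perp$. We write covectors as $(\xi,u)\in TX\oplus\mathfrak h^\perp$. The covariant derivative $D$ makes constant elements of $\mathfrak g$ parallel along horizontal curves, and $D^2$ is its symmetrized square.

**Lemma 3.3.** *With a suitable sign convention for $\Omega$,*
$$\kappa\big((\xi,u),(\eta,0)\big)=R_X(\xi,\eta)+\langle(D_\eta\Omega)(\xi,\eta),u\rangle+\tfrac14|\langle\Omega(\eta,\cdot),u\rangle|^2+\tfrac12D^2_{\eta\eta}S(u,u).\tag{I}$$
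*Suppose that $u,v$ commute, that $S$ preserves their span, and that they lie in a parallel subbundle orthogonal to the values of $\Omega$. Then*
$$\begin{aligned}\kappa\big((\xi,u),(\eta,v)\big)={}&R_X(\xi,\eta)+\tfrac12\big(D^2_{\xi\xi}S(v,v)-2D^2_{\xi\eta}S(u,v)+D^2_{\eta\eta}S(u,u)\big)\\&+\tfrac14\big(|DS(u,v)|^2-\langle DS(u,u),DS(v,v)\rangle\big).\end{aligned}\tag{II}$$

*Proof.* For one-forms $\alpha,\beta$ with dual fields $U,V$, put
$$\Gamma_{\alpha\beta}=\tfrac12\big(d\langle U,V\rangle+\iota_Ud\beta+\iota_Vd\alpha\big).$$
Then $\nabla_UV=\Gamma_{\alpha\beta}^\sharp+\frac12[U,V]$. Substitution into the definition of curvature gives the following identity; compare [MMM] for closed forms.
$$\begin{aligned}R(U,V)={}&|\Gamma_{\alpha\beta}|^2-\langle\Gamma_{\alpha\alpha},\Gamma_{\beta\beta}\rangle-\tfrac34|[U,V]|^2\\&+\tfrac12\big(UU|V|^2+VV|U|^2-(UV+VU)\langle U,V\rangle\big)\\&+U\,d\beta(V,U)+V\,d\alpha(U,V)+\tfrac12d\beta(U,[U,V])-\tfrac12d\alpha(V,[U,V]).\end{aligned}$$

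Locally $M=(X\times G)/H$. Extend $S$ by the identity on $\mathfrak h$. Extend $\xi,\eta,u,v$ by radial parallel transport, obtaining invariant forms on $X\times G$. For $g_N$ we have $U=\xi+(S+N)u$, and similarly for $V$.

In both cases of the lemma, at the chosen point,
$$[U,V]=(D_\xi S)v-(D_\eta S)u-\Omega(\xi,\eta).$$
This vector is vertical and independent of $N$. Its squared length, and hence also the O'Neill term of $X\times G\to M$, is $O(1/N)$.

On invariant fields $\xi'+u'$ and $\eta'+v'$, the form $d\alpha$ equals
$$d\xi^\flat(\xi',\eta')+\langle u,\Omega(\xi',\eta')\rangle+\langle D_{\xi'}u,v'\rangle-\langle D_{\eta'}u,u'\rangle-\langle u,[u',v']\rangle.$$
At the chosen point $Du=0$ and $D_\xi D_\eta u=\pm\frac12[\Omega(\xi,\eta),u]$. The terms involving only $\xi,\eta$ sum to $R_X$. The rest of the second line of the identity gives the $D^2S$ terms.

In case (I), we have $\Gamma_{\beta\beta}=0$ and $\Gamma_{\alpha\beta}=\frac12\langle u,\Omega(\eta,\cdot)\rangle$. The third line gives the $D\Omega$ term.

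In case (II), we have $\Gamma_{\alpha\beta}=\frac12DS(u,v)$, and similarly for $\Gamma_{\alpha\alpha}$ and $\Gamma_{\beta\beta}$. Each remaining term of the third line has the form $\langle Z_1,[Z_2,Z_3]\rangle$ with two entries in the abelian span of $u,v$, so it vanishes. ∎

Both constructions below use hypersurfaces $|w|^2+\Phi(z)=1$ in $\mathbb R\times\mathbb R^{14}$, where
$$\Phi''>0,\qquad\Phi(z)=z^2\ \ (z\le0),\qquad 0<\Phi'\ll1\ \ (z>0).\tag{3.2}$$
The southern half is a unit hemisphere. Put $\varkappa=(|w|^2+\Phi'^2/4)^{-1/2}\ge\frac12$. Then
$$\mathrm{II}=\tfrac\varkappa2\operatorname{Hess}(|w|^2+\Phi),\qquad \operatorname{Hess}_Mz=-\tfrac12\Phi'\varkappa\,\mathrm{II}.\tag{3.3}$$

## 4. The quaternionic classes

These spheres are positively curved by [LLY, Theorem C]. To add them to other spheres we need the following refinement.

**Proposition 4.1.** *The image of $\sigma_{11,3}$ lies in $\Theta_{15}^+$.*

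*Proof.* Let $S^3$ act by left multiplication on $\mathbb R^7\oplus\mathbb H^2$, and take $z$ to be one of the fixed coordinates. Choose a tube $S^3\times D^{11}$ of free orbits in the open southern hemisphere. Let $\gamma:D^{11}\to S^3$ equal $1$ near the boundary, and define
$$f_R(g,d)=(g\gamma(d)^{-1},d),\qquad f_L(g,d)=(\gamma(d)g,d).$$
A free orbit is equivariantly isotopic to the unit sphere of the first copy of $\mathbb H$. Its equivariant framing differs from the standard one by multiplication on the second copy, which is a generator $\iota$ of $\pi_3SO(11)$. Thus $\Sigma_{f_Lf_R}=\pm\sigma_{11,3}(\operatorname{Ad}\gamma,\iota)$, and these classes exhaust the image.

On the tube, $\sec_X\ge1$ and $\operatorname{Hess}_Xz\ge c$. Consider any compact family of changes of the connection and of $S$, supported in the tube. After adding $\lambda zT$, formula (I) gives
$$\kappa\ge|\xi\wedge\eta|^2-C|\xi\wedge\eta||\eta||u|+(c\lambda-C)|\eta|^2|u|^2.$$
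This is positive for large $\lambda$. Since $S^3$ has rank one, it covers all critical pairs.

Next choose $\Phi'\le1/\lambda$. Lemma 3.2, with $\Lambda=1/\varkappa$, shows that the unmodified cometrics $g^{-1}+\lambda'zT$ have $\kappa>0$ everywhere, for $0\le\lambda'\le\lambda$.

We apply this as follows. First deform the data so that, on a smaller tube containing the support of $\gamma$, the connection is the product connection and $S=1+\lambda z$. Call the result $h$. By Lemma 3.1, $h_N$ is joined to $g_N$ through positively curved metrics for large $N$. Letting $N\to0$ and $\Phi\to z^2$ joins $g_N$ to $g_\circ$.

Linear interpolation of connections joins $h_N$ to $f_R^*h_N$. For $f_L$, apply the same argument on the smaller tube to the *right* action of $S^3$, which preserves $h$ there and has the same tensor $T$. Hence $\Sigma_{f_R}$ and $\Sigma_{f_L}$ lie in $\Theta_{15}^+$, and so does their sum. ∎

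## 5. A curvature criterion for $G_2$

From now on $G=G_2$, with the inner product on $\mathfrak g$ induced from $\Lambda^2\mathbb R^7$. For standard facts about $G_2$ and the cross product, see [HL].

Let $x,y\in S^6$ make an angle $t\in(0,\pi)$. Put
$$\Pi=\operatorname{span}(x,y),\qquad e=\frac{x\times y}{\sin t},\qquad P=\Pi\oplus\mathbb Re.$$
Let $J$ be the quarter turn of $\Pi$ from $x$ towards $y$. We have $\mathfrak g=\mathfrak h\oplus\mathfrak k\oplus\mathfrak m$, where:

* the isotropy algebra $\mathfrak h$ consists of the anti-self-dual forms on $P^\perp$;
* its centralizer $\mathfrak k$ acts on $P$ by rotations, and is identified isometrically with $P$;
* $\mathfrak m=\{u\in\operatorname{Hom}(P,P^\perp):\sum f_j\times u(f_j)=0\}$, for any orthonormal basis $(f_j)$ of $P$.

**Lemma 5.1.** *Every two-dimensional abelian subalgebra contained in $\mathfrak h^\perp$ has the form*
$$\mathfrak t=\Big\{\sum u_j\,f_j\wedge f_j':u_1+u_2+u_3=0\Big\}\subset\mathfrak m,$$
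*where $(f_j)$ is an orthonormal basis of $P$ and the $f'_j\in P^\perp$ are orthonormal. Every orthonormal basis occurs, and every element of $\mathfrak m$ lies in such a $\mathfrak t$.*

*Proof.* A Cartan subalgebra is $\{\sum u_j\omega_j:\sum u_j=0\}$, where the $\omega_j$ are area forms of three orthogonal planes and $\omega_1+\omega_2+\omega_3\perp\mathfrak g$. If it is orthogonal to $\mathfrak h$, then so is each $\omega_j$.

The restriction of $\omega_j$ to $P^\perp$ is then self-dual and decomposable, hence zero. So $P^\perp$ projects into a line in each of the three planes. By dimension, $P^\perp$ is the sum of these three lines and the remaining axis. This gives the stated form.

The stabilizer $SO(4)$ of $P$ acts on $P$ as $SO(3)$, and $G_2/SO(4)$ is a symmetric space of rank two with tangent space $\mathfrak m$. This gives the last two claims. ∎

For a symmetric form $B$ on $P$, define a form on $\mathfrak m$ by
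$$S_B(u,u)=\tfrac23(\operatorname{tr}B)|u|^2-\sum B_{jk}\langle u(f_j),u(f_k)\rangle.$$
Let $u\mapsto u^\dagger$ be a quarter turn of $\mathfrak t$. Since $u_j^2+(u_j^\dagger)^2=\frac23|u|^2$, for $u,v\in\mathfrak t$ we have
$$S_B(u,v)=\sum_jB_{jj}u_j^\dagger v_j^\dagger,\qquad\det(S_B|_{\mathfrak t})=\tfrac13\sum_{j<k}B_{jj}B_{kk}.\tag{5.1}$$

On $S^6\times S^6$, let $T_1,T_2$ be the round cometrics of the factors. Let $T'$ be the analogue of $T$ for the diagonal action of $SO(7)$. Define
$$\mathbf E=\tfrac23T'-T,\qquad\mathbf C_1(\alpha,\alpha)=\tfrac13\sin^2t\,|\alpha_2^\perp|^2,\qquad\mathbf C_2(\alpha,\alpha)=\tfrac13\sin^2t\,|\alpha_1^\perp|^2,$$
where $\perp$ denotes the component in $P^\perp$. These tensors are smooth everywhere, because $2\sin t\,|w^\perp|$ is the length of the associator $[x,y,w]$. Our fibre cometrics are
$$\mathbf F=v_1T_1+v_2T_2+k_1\mathbf C_1+k_2\mathbf C_2+\omega\mathbf E+sT,\qquad v_i\ge0,\quad v_1+v_2>0.$$
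They are positive on covectors annihilating the orbits, so they become positive definite after adding $NT$. Put
$$\ell=(v_1+v_2)^{-1/2},\quad p=\ell^2v_1,\quad q=1-p,\quad A=\frac{v_2xx^T+v_1yy^T}{\sin^2t},\quad E=1-2ee^T.$$

**Lemma 5.2.** *For $\mathbf F$, we have $|dt|=1/\ell$, and the horizontal lift of $\partial_t$ is $(-pJx,qJy)$. The form $S$ is block diagonal, with*
$$S|_{\mathfrak k}=\tfrac32\big(A+\ell^2v_1v_2ee^T\big)+s,\qquad S|_{\mathfrak m}=S_B,$$
*where*
$$B=3A+s+\Delta,\qquad\Delta=\omega E+k_1xx^T+k_2yy^T.$$

*Proof.* The covector $dt=(-Jx,Jy)$ is annihilated by $T$, $T'$ and $\mathbf C_i$. This gives the first two claims. The form $S$ is block diagonal by $H$-invariance.

Put $\gamma=x\times\alpha_1+y\times\alpha_2$. In general $T(\alpha,\alpha)=T'(\alpha,\alpha)-\frac13|\gamma|^2$.

Suppose $\alpha_1,\alpha_2\in P$. Then $T'=|\gamma|^2$, $T=\frac23|\gamma|^2$ and $\mathbf E=\mathbf C_i=0$. Solving for the covector orthogonal to $dt$ with given $\gamma$ yields
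$$\sum v_i|\alpha_i|^2=A(\gamma,\gamma)+\ell^2v_1v_2\langle e,\gamma\rangle^2.$$
This is the formula on $\mathfrak k$.

Suppose $\alpha_1,\alpha_2\in P^\perp$. The moment is
$$u(w)=\langle w,x\rangle\alpha_1+\langle w,y\rangle\alpha_2+\tfrac13w\times\gamma.$$
Use the basis $(f_j)=(x,Jx,e)$ and put $w_j=f_j\times u(f_j)$, so that $\sum w_j=0$. Then
$$\sin^2t\,|\alpha_2|^2=|w_2-w_3|^2=2|u|^2-3|w_1|^2=3S_{xx^T}(u,u),$$
and symmetrically for $\alpha_1$. Finally,
$$S_E(u,u)=2|u(e)|^2-\tfrac13|u|^2=\tfrac13\big(|\gamma|^2-T'(\alpha,\alpha)\big)=\mathbf E(\alpha,\alpha).\qquad∎$$

Now let the coefficients depend on a point of a surface $Y$; we also allow $\omega$ to depend on $t$. Consider
$$g_Y^{-1}+\delta^{-2}\mathbf F\quad\text{on }Y\times S^6\times S^6.\tag{5.2}$$
Its principal quotient is $X=Y\times(0,\pi)$, with metric $g_Y+\delta^2\ell^2dt^2$. If $Y$ is positively curved and $\operatorname{Hess}\ell<0$, then $\sec_X\ge c$ over compact subsets of $Y$, independently of $\delta$.

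Horizontal curves preserve $\Pi$ and $e$. Thus $E$ is parallel, and $\Omega$ is a constant multiple of $(dp\wedge dt)\,e\in\mathfrak k$. For a symmetric form we abbreviate $B(w,w)$ to $B(w)$.

**Proposition 5.3.** *Suppose $\sec_X>0$. Suppose the following hold, with $c>0$ independent of $t$ and locally uniform on $Y$.*

**(C1)** *For $u\in\mathfrak k$,*
$$\kappa\big((\xi,u),(\eta,0)\big)\ge c\big(|\xi\wedge\eta|^2+|\eta|^2(|u|^2+A(u))\big).$$

**(C2)** *For every orthonormal basis $(f_j)$ of $P$ and all $\zeta_j\in TX$ with $\sum\zeta_j=0$,*
$$\sum_j(D^2_{\zeta_j\zeta_j}B)(f_j)\ge c\sum_j|\zeta_j|^2\big(1+A(f_j)\big).$$

**(C3)** *For every orthonormal eigenbasis $(f_j)$ of $B$,*
$$\mathcal G:=-\sum_{j<k}\big\langle(DB)(f_j),(DB)(f_k)\big\rangle>0.$$

*Then $\kappa>0$ on all independent pairs, including those at $t=0,\pi$.*

*Proof. Dependent moments at a principal point.* We may assume that the pair is $(\xi,u),(\eta,0)$. Formula (I) is the sum of its value for the $\mathfrak k$-part of $u$ and a Hessian term for the $\mathfrak m$-part. Place the $\mathfrak m$-part in a subalgebra $\mathfrak t$, and use (5.1) and (C2) with $\zeta_j=u_j^\dagger\eta$. Together with (C1), this gives
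$$\kappa\ge c|\alpha\wedge\beta|^2,\tag{5.3}$$
uniformly in $t$. The norm is that of one fixed $g_N$.

*Independent moments at a principal point.* For a critical pair, $u,v$ span some $\mathfrak t$, and we may take them orthonormal. The isotropy condition reads
$$\sum_{j<k}B_{jk}(u_jv_k-u_kv_j)\langle Zf_j',f_k'\rangle=0\qquad(Z\in\mathfrak h).$$
The three minors equal $\pm1/\sqrt3$, and the anti-self-dual parts of the $f_j'\wedge f_k'$ are independent. Hence $(f_j)$ is an eigenbasis of $B$, and $S$ preserves $\mathfrak t$. Put $\zeta_j=v_j^\dagger\xi-u_j^\dagger\eta$. Formulas (II) and (5.1) give
$$\kappa=R_X(\xi,\eta)+\frac1{2\delta^2}\sum_j(D^2_{\zeta_j\zeta_j}B)(f_j)+\frac{\mathcal G}{12\delta^4}>0.\tag{5.4}$$

*Singular points.* At a point $o$ with $t=0$ or $\pi$, the isotropy group is $SU(3)$ and the normal space is $TY\oplus\mathbb C^3$. The moments of a critical pair are dependent, because the normal homogeneous space $G_2/SU(3)$ is a round sphere. So we may assume that $V$ is normal to the orbit. The isotropy condition says that the $\mathbb C^3$-components of $U,V$ are real multiples of one unit vector $n$.

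Move to the principal point $o_d=\exp(dn)$, identifying tangent spaces by parallel transport. Its normal space is within $O(d)$ of $TY\oplus\mathbb Rn$. It therefore contains a vector $V_d=V\pm\sqrt d\,n+O(d)$ whose $n$-component has size at least $\sqrt d/2$.

The functional $Z\mapsto\langle\nabla_UZ^*,V_d\rangle$ on $\mathfrak{su}(3)$ is $O(d)$. It vanishes on $\mathfrak h$, since $H$ fixes $V_d$. As $\mathfrak{su}(3)n=n^\perp\subset\mathbb C^3$, we can cancel the functional by adding to $U$ a vector of length $O(\sqrt d)$ in $n^\perp$. Call the result $U_d$.

For $(U_d,V_d)$, the numerator in (3.1) depends only on the component $Z_1$ of $Z$ in $\mathfrak{su}(3)^\perp$. Moreover $|Z^*(o_d)|\ge(1-o(1))|Z_1^*(o)|$, because the action fields of the two components become orthogonal. Hence
$$\kappa(U,V)\ge\limsup_{d\to0}\kappa(U_d,V_d),$$
which is positive by (5.3). ∎

## 6. Estimates on the fibres

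In this section the coefficients do not depend on $t$. Write $\zeta=(\eta,\tau\partial_t)$. Let $\mathsf H$ denote the second covariant derivative along the curve with velocity $\zeta$ that projects to a geodesic of $Y$ and has $\ell^2\tau$ constant. It is independent of $\delta$, and
$$D^2_{\zeta\zeta}=\mathsf H+\delta^2\tau^2\ell\,D_{\nabla\ell}.\tag{6.1}$$

For $w\in P$ with projection $\bar w$ to $\Pi$, write $J\bar w=a_1x+a_2y$. Put $b_1=pa_1$ and $b_2=qa_2$. Then
$$A(w)=v_1a_1^2+v_2a_2^2,\qquad |a_1|=\frac{|\langle y,w\rangle|}{\sin t},\qquad|a_2|=\frac{|\langle x,w\rangle|}{\sin t}.$$
Also $\big||a_1|-|a_2|\big|\le|\bar w|\le|a_1|+|a_2|$. In particular, $|a|\le C(|b|+|w|)$.

**Lemma 6.1.** *Let primes denote derivatives along the curve above, with $w$ parallel.*

(a) *If $v_i=\nu_i/r_i^2$, with $\nu_i$ constant and $\operatorname{Hess}r_i=-r_i\mathcal K$, then*
$$\mathsf HA(w)=\sum_iv_i\Big[6\Big(a_i'-\frac{r_i'}{r_i}a_i\Big)^2+2\mathcal K(\eta)a_i^2+2\tau^2b_i^2\Big].$$

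(b) *Suppose the $v_i$ are bounded in $C^2$, and that $\ell\le1$ and $\operatorname{Hess}\ell\le-c$. Then, uniformly in $t$ and $p$,*
$$\mathsf HA(w)\ge c\big(|\eta|^2|a|^2+\tau^2|b|^2\big)-C|\eta|^2|w|^2.$$

*Proof.* Differentiating $a_1x+a_2y$ gives
$$a_1'=\tau\frac{b_2-b_1\cos t}{\sin t},\qquad a_2'=\tau\frac{b_1-b_2\cos t}{\sin t}.$$
Hence $Q=a_i'^2+\tau^2b_i^2$ is independent of $i$. Put $v=v_1+v_2$. Since $\tau b_i=(\ell^2\tau)v_ia_i$, a second differentiation gives
$$\sum v_ia_ia_i''=\sum(v_i'a_ia_i'+v_ia_i'^2)+vQ.$$
Therefore
$$\mathsf HA(w)=\sum_i\big(v_i''a_i^2+6v_i'a_ia_i'+4v_ia_i'^2\big)+2vQ.$$
This proves (a). It also proves (b) when $\sin t$ is bounded below.

Near $t=0$ we have $a_2=-a_1+O(|w|)$ and $a_2'=-a_1'+O(t\sqrt Q)$. The expression becomes
$$6v\Big(a_1'-\frac{\ell'}\ell a_1\Big)^2-2v\frac{\ell''}\ell a_1^2+2v\tau^2b_1^2,$$
up to an error of size at most $C(|\eta||w|+t\sqrt Q)(|\eta||a|+|\eta||w|+\sqrt Q)$. The main term is at least $c(|\eta|^2a_1^2+Q)$, which proves (b). The case $t\to\pi$ is symmetric. ∎

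The vector $x$ rotates with angular velocity $-p\tau=-(\ell^2\tau)v_1$. With $n=\langle x,w\rangle$ and $\tilde n=\langle Jx,w\rangle$, this gives
$$\mathsf H(kxx^T)(w)=k''n^2+2kp^2\tau^2(\tilde n^2-n^2)-(4pk'+2k\ell^2v_1')\tau n\tilde n.\tag{6.2}$$

**Lemma 6.2.** *Let $(f_j)$ be an orthonormal basis of $P$, and let $x\perp e$ be a unit vector of $P$. For real triples $\alpha,\beta$ with sum zero, put $\|\alpha\|_x^2=\sum\langle x,f_j\rangle^2\alpha_j^2$. Then*
$$\sum|\bar f_j|^2\alpha_j^2\ge\tfrac13|\alpha|^2,\qquad\Big|\sum E(f_j)\alpha_j\beta_j\Big|\le C\big(\|\alpha\|_x|\beta|+\|\beta\|_x|\alpha|\big).$$

*Proof.* The first inequality follows from $\sum\langle e,f_j\rangle^2\alpha_j^2\le\max\alpha_j^2\le\frac23|\alpha|^2$.

For the second, assume $\langle x,f_1\rangle^2\ge\frac13$. Then $\alpha_1$ and $\alpha_2+\alpha_3$ are $O(\|\alpha\|_x)$, and likewise for $\beta$. Up to an allowed error, the sum is $(E(f_2)+E(f_3))\alpha_2\beta_2$. Now
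$$E(f_2)+E(f_3)=2\langle e,f_1\rangle^2\le2\big(\langle x,f_2\rangle^2+\langle x,f_3\rangle^2\big),$$
and $|\langle x,f_j\rangle\alpha_2|\le C\|\alpha\|_x$ for $j=2,3$. ∎

Separating the derivatives along $t$ and along $Y$, write
$$\mathcal G=(\delta\ell)^{-2}\mathcal G_t+\mathcal G_Y.$$

**Lemma 6.3.** *Assume $\omega\ge0$, $k_1\ge0$ and $k_2=0$ locally. The following statements also hold with the indices exchanged.*

(a) *Suppose $0<p<1$. Then $\mathcal G_t\ge0$, with strict inequality for $t\ne\pi/2$. Near $t=0,\pi$ we have, locally uniformly on $Y$,*
$$\mathcal G_t\ge c/\sin^2t,\qquad|\mathcal G_Y|\le C/\sin^2t.$$
*Adding a function $\psi(t)\ge0$ to $\omega$ preserves the eigenbases and adds $\psi'^2$ to $\mathcal G_t$.*

(b) *Where $\omega\equiv0$ and $v_2\ge c$, we have $\mathcal G_t\ge0$ and*
$$\mathcal G_Y=-\langle\nabla s,2\nabla k_1+3\nabla s\rangle+\frac{12\langle\nabla s,\nabla\ell\rangle}{\ell^3\sin^2t}+O\Big(\frac{v_1+|dv_1|}{\sin^2t}\Big).$$

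*Proof.* Put $B_0=3A+k_1xx^T$. If $0<p<1$, then $B_0$ is positive definite on $\Pi$, so $e$ spans the lowest eigenspace of $B$. The eigenbases are therefore $(f_1,f_2,e)$, where $f_1,f_2$ are eigenvectors of $B_0$ with eigenvalues $\varrho_1\ge\varrho_2$.

Put $d_j=(D_tB_0)(f_j)$. After adding $\psi$, the diagonal of $D_tB$ is $(d_1+\psi',d_2+\psi',-\psi')$. Thus
$$\mathcal G_t=-d_1d_2+\psi'^2.$$
At $t=\pi/2$ we have $d_1+d_2=0$, so $-d_1d_2\ge0$. By symmetry it remains to consider $t<\pi/2$.

Put $V_i=3v_i$. Testing $B_0$ on $Jx$ and $Jy$ gives $\varrho_2<V_1$ and $\varrho_2<V_2+k_1$. The characteristic equation can be written as
$$\big(V_2+(V_2+k_1-\varrho_2)\tan^2t\big)(V_1-\varrho_2)=\varrho_2V_1.$$
Implicit differentiation gives $d_2>0$. As $t\to0$, we have $\varrho_2\to V_1V_2/(V_1+V_2)$ and $d_2\ge ct$. The trace of $B_0$ is $(V_1+V_2)/\sin^2t+k_1$. Hence $d_1<0$, and $d_1\le-c/t^3$ near $0$. This proves the claims about $\mathcal G_t$.

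For $w=f_2$, the bound $\varrho_2\le3v_1$ gives $a_1^2\le1$ and $a_2^2\le v_1/v_2$. Therefore, along $Y$,
$$(DB_0)(f_2)=O(v_1+|dv_1|),\qquad(DB_0)(f_1)=O(\sin^{-2}t).$$
This bounds $\mathcal G_Y$. When $\omega\equiv0$,
$$\mathcal G_Y=-\langle(DB_0)(f_1),(DB_0)(f_2)\rangle-2\langle\nabla s,\nabla\operatorname{tr}B_0\rangle-3|\nabla s|^2,$$
which gives (b). If $p=0$ and $\omega\equiv0$, then $f_1=\pm x$ and $\mathcal G_t=0$, and the formula in (b) holds without error. ∎

## 7. Convex functions and a Hopf link

When $v_1=\omega=k_2=0$, the fibre has an extra circle symmetry, but $\mathcal G_t$ vanishes. By Lemma 6.3(b), we then want $k_1$ to decrease quickly in the direction of $\nabla s$. The next lemma achieves this along two linked curves while preserving convexity.

Let $\mathsf Q=[0,\infty)^2$, with Euclidean coordinates $r=(r_1,r_2)$. The parameter $\theta\in[0,1]$ will index our path of metrics. Derivatives are taken only in $r$.

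**Lemma 7.1.** *There are smooth functions $s,\omega,k_1,k_2$ on $\mathsf Q\times[0,1]$, and a Hopf link $L_1\cup L_2$ in the interior of $\{|r|<10\}$, with the following properties.*

(a) *The functions $\omega,k_1,k_2$ are nonnegative and vanish for $|r|\ge10$. The sets $Z_i=L_i\cup\operatorname{supp}k_i$ are disjoint and lie in $\{0<\theta<1\}$. The set $Z_1$ misses $\{r_1=0\}$, and meets $\{r_2=0\}$ only where $\theta<1/3$. The set $Z_2$ misses $\{r_2=0\}$, and meets $\{r_1=0\}$ only where $\theta>2/3$.*

(b) *$\operatorname{Hess}s\ge c$ and $\partial_is\ge cr_i$.*

(c) *For all fixed unit vectors $x,y\in\Pi$, all orthonormal bases $(f_j)$ of $P$, and all $\eta_j\in\mathbb R^2$ with sum zero,*
$$\sum_j\big(\partial^2_{\eta_j\eta_j}(s+\Delta)\big)(f_j)\ge c\sum_j|\eta_j|^2.$$

(d) *Near $L_i$ we have $\omega=0$ and $\langle\nabla s,2\nabla k_i+3\nabla s\rangle<0$.*

*Proof. Coordinates.* Choose a smooth function $\varphi(\theta)\in[0,\pi/2]$, equal to $0$ for $\theta\le1/3$ and to $\pi/2$ for $\theta\ge2/3$. For a small $d>0$, define coordinates $(\sigma,\rho)$ by
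$$r=(0,7\sin\varphi)+\sigma(\cos\varphi,-\sin\varphi)+d\rho\,(\sin\varphi,\cos\varphi).$$
The segment $\rho=0$, $0\le\sigma\le7$ slides like a ladder from one edge of $\mathsf Q$ to the other. Points of $\mathsf Q$ with $\rho<0$ have $0\le\sigma\le7$. There are no such points when $\theta\le1/3$ or $\theta\ge2/3$.

*Profiles in $\rho$.* Fix $s_0$ with $s_0''>0$ and $0<s_0'<1/10$. For small $a>0$, let $h$ be smooth and convex, with $h''$ even, $h(\rho)=0$ for $\rho\le-a$, and $h(\rho)=\rho$ for $\rho\ge a$.

Choose $k_0\ge0$, supported in $[2,4]$, such that
$$k_0=10a-\tfrac74h(\rho-3)\ \text{ on }[\tfrac52,3+4a],\qquad|k_0''|\le\tfrac12s_0''\ \text{ on }[2,\tfrac52].$$
This is possible for small $a$. Choose a convex function $s_1$, vanishing for $\rho\le3+3a$, with $s_1''\ge|k_0''|$ on $[3+4a,4]$. Put
$$\omega_0=h(3-\rho),\qquad\tilde s=s_0+h(\rho-3)+s_1.$$
The matrix $1+E$ is twice the projection onto $\Pi$, so $1+E-\frac74xx^T\ge0$. Therefore
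$$\tilde s''+\omega_0''E+\phi\,k_0''xx^T\ge\tfrac12s_0''\qquad(0\le\phi\le1).\tag{7.1}$$
On the window $3+a<\rho<3+3a$, we have
$$\omega_0=0,\qquad2k_0'+3\tilde s'<-\tfrac72+\tfrac{33}{10}<0.\tag{7.2}$$

*The link.* In the rectangle $1<\sigma<6$, $0<\theta<1$, choose simple closed curves $C_1,C_2$ that cross transversely at exactly two points. Require one crossing $P_1$ to have $\theta<1/3$, and the other, $P_2$, to have $\theta>2/3$. Let $D_i$ be the distance from $P_i$, in units so small that the disk $D_i\le7$ lies in the same third of the rectangle as $P_i$.

Let $L_i$ be a graph over $C_i$. Its height $\rho$ is $1/2$ where $D_i\le4$, is $3+2a$ where $D_i\ge5$, and lies between these values elsewhere. Each curve passes once under the other, so they form a Hopf link.

*The functions near the undercrossings.* Choose thin closed neighbourhoods of $C_1$ and $C_2$ that meet only where $D_1<2$ or $D_2<2$. Choose cutoffs $\phi_i,\gamma_i$, supported in the neighbourhood of $C_i$, and functions $\rho_i(\sigma,\theta)\in[1,4]$, such that:

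* $\phi_i=0$ where $D_i\le3$, and $\phi_i=1$ near $C_i\cap\{D_i\ge5\}$;
* $\gamma_i=0$ where $D_i\ge7$, and $\gamma_i=1$ near $C_i\cap\{D_i\le5\}$;
* $\rho_i=1$ where $D_i\le2$, and $\rho_i=4$ where $D_i\ge3$.

Let $W$ be smooth and zero on $(-\infty,0]$, with $W',W''>0$ on $(0,\infty)$. For a large constant $\Lambda$, put
$$\tilde k_i=\phi_ik_0(\rho)+\Lambda\gamma_iW(\rho_i-\rho).$$
The second term is convex and nonincreasing in $\rho$.

The arc $L_i\cap\{D_i\le5\}$ lies in the open set $O_i=\{\gamma_i>0,\ 0<\rho<\rho_i\}$. Multiply $\omega_0$ by a cutoff that vanishes near these two arcs and equals $1$ outside a compact subset of $O_1\cup O_2$. Multiply it also by a cutoff in $\sigma$ that equals $1$ on $[-1,8]$ and is supported in $[-2,9]$. Call the result $\tilde\omega$, and let $\tilde\Delta$ be the corresponding matrix.

For triples $\alpha$ with sum zero, we claim that
$$\sum_j\big(\partial_\rho^2(\tilde s+\tilde\Delta)\big)(f_j)\,\alpha_j^2\ge\tfrac14s_0''|\alpha|^2.\tag{7.3}$$
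Away from the two cutoffs, this follows from (7.1). Where the $\sigma$-cutoff acts, we have $\tilde k_i=0$, and $1+\phi E\ge0$ for $0\le\phi\le1$.

On the compact subset of $O_1$, the first cutoff costs at most $C\|\alpha\|_x|\alpha|$, by Lemma 6.2. The term with $\Lambda$ contributes at least $c\Lambda\|\alpha\|_x^2$. The same holds on $O_2$ with $y$ in place of $x$. This proves (7.3) for large $\Lambda$.

For large $\Lambda$ we also have $2\partial_\rho\tilde k_i+3\tilde s'<0$ on the two arcs. On the rest of $L_i$, this inequality follows from (7.2).

*Rescaling.* Finally put
$$s=d\tilde s+\varepsilon|r|^2,\qquad\omega=d\tilde\omega,\qquad k_i=d\tilde k_i.$$
Choose $\varepsilon$ small, and then $d$ small. Properties (b) and (d) follow from $\tilde s'>0$ and the inequalities above.

For (c), split each $\eta_j$ into its Euclidean components $\eta_j^\rho,\eta_j^\sigma$. The dependence on $\sigma$ is confined to $0\le\rho\le4$. There, (7.3) bounds the sum below by
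$$\frac cd|\eta^\rho|^2-C|\eta^\rho||\eta^\sigma|-Cd|\eta^\sigma|^2+2\varepsilon|\eta|^2,$$
which is positive definite for small $d$. Elsewhere the sum is at least $2\varepsilon|\eta|^2$.

Over $\{D_i<2\}$, the set $Z_i$ lies in $\{\rho\le1\}$, while the other set lies in $\{\rho\ge2\}$. Thus $Z_1$ and $Z_2$ are disjoint. The rest of (a) holds by construction. ∎

## 8. The path of metrics

Let
$$Y=\{r_1^2+r_2^2+\Phi(z)=1,\ r_i\ge0\},$$
with $\Phi$ as in (3.2), to be fixed in Step 4. This surface is the quotient of $S^{14}$ by $O(7)\times O(7)$. Over its interior $Y^\circ$, the sphere is $Y^\circ\times S^6\times S^6$. With $\mathcal K=\varkappa\,\mathrm{II}_Y>0$, we have
$$\operatorname{Hess}r_i=-r_i\mathcal K,\qquad\operatorname{Hess}z=-\tfrac12\Phi'\mathcal K.$$

Parameters are chosen in the order in which they are fixed below. The parameter $\delta$ remains free until Step 7.

### Step 1. Transfer to $Y$

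Replace each function $f$ of Lemma 7.1 by $\varepsilon f(r/\varepsilon)$, and regard it as a function on the southern cap $|r|\le20\varepsilon$. Its Hessian is $\varepsilon^{-1}\partial^2f+O(\varepsilon|\partial f|)$. For small $\varepsilon$, properties (b)–(d) therefore hold in the metric of $Y$. In particular, $\langle\nabla s,\nabla r_i\rangle\ge cr_i$.

Extend $\omega,k_1,k_2$ by zero. Extend $s$ by taking its regularized maximum with a steep increasing affine function of $z$, the switch occurring in $10\varepsilon<|r|<20\varepsilon$. This preserves (b) on the cap. Outside the cap, $s$ is affine in $z$.

We will multiply all four functions by a large number $\lambda$, keeping their names.

### Step 2. The coefficients $v_i$ and the twisting

For small $\nu>0$, choose smooth functions $\nu_1(\theta),\nu_2(\theta)\ge\nu$ with sum $1$. Require $\nu_1=\nu$ for $\theta\le1/3$, and $\nu_2=\nu$ for $\theta\ge2/3$. Put
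$$v_i^0=\nu_i/r_i^2,\qquad\ell=(v_1^0+v_2^0)^{-1/2}\le1.$$
The function $\ell$ is concave, increasing and homogeneous of degree one in $r$. Hence $\operatorname{Hess}\ell\le-\ell\mathcal K$. On the cap we also have $\langle\nabla s,\nabla\ell\rangle\ge c\lambda\ell$.

Choose closed solid tori $\mathcal T_i\subset\operatorname{int}\mathcal T_i'$ around $L_i$, thin enough that (d) holds on $\mathcal T_i'$. Choose cutoffs $\chi_1,\chi_2$ with disjoint compact supports in the interior of the cap times $(0,1)$, such that:

* $\chi_1=1$ near $\mathcal T_1'\cup(Z_1\cap\{\theta\ge1/3\})$, and $\chi_1=0$ near $Z_2$;
* $\chi_2=1$ near $\mathcal T_2'\cup(Z_2\cap\{\theta\le2/3\})$, and $\chi_2=0$ near $Z_1$.

Let $K$ be the union of their supports. Let $g_i$ be a smooth function with values in $[0,1]$ that vanishes exactly on $\mathcal T_i$. These choices do not depend on $\lambda$ or $\nu$. Define
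$$p=(1-\chi_1-\chi_2)\ell^2v_1^0+\nu\chi_1g_1+\chi_2(1-\nu g_2),\qquad v_1=p/\ell^2,\quad v_2=(1-p)/\ell^2.$$
These coefficients have the following properties.

* Off $K$ we have $v_i=v_i^0$. On $K$ the $v_i$ are bounded in $C^2(Y)$, independently of $\nu$.
* We have $p=0$ exactly on $\mathcal T_1$, and $p=1$ exactly on $\mathcal T_2$.
* On $Z_i\cup\mathcal T_i'$ we have $v_i+|dv_i|=O(\nu)$.

Over $\mathcal T_1$, the fibre cometric is $v_2T_2+k_1\mathbf C_1+sT$. It is invariant under the $G_2$-equivariant circle action
$$(x,y)\longmapsto\big(x,\exp(\vartheta\,x\times)y\big).\tag{8.1}$$
Fix a circle bundle with connection over $\mathcal T_1$, trivialized with trivial connection near the boundary, and with total curvature $2\pi$ on a meridian disk. Replace $\mathcal T_1\times S^6\times S^6$ by the associated bundle, and use the horizontal lift of $g_Y^{-1}$ in (5.2). Do the same over $\mathcal T_2$, with $x$ and $y$ exchanged.

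Over $\mathcal T_1$, horizontal curves still preserve $x$ and $P$, and $S$ involves no other direction. Thus Proposition 5.3 and the formulas for $DS$ and $D^2S$ are unchanged. The only difference is that $\Omega$ is now a fixed two-form on $Y$ times the parallel vector $x\in\mathfrak k$. The same applies over $\mathcal T_2$.

### Step 3. The choice of $\lambda$ and $\nu$

On $K$ we have $|D\Omega|\le C/\delta$ and $\operatorname{Hess}_Xs\ge c\lambda$, with constants independent of $\nu$ and $\delta$. The function $\ell^2v_1v_2$ has bounded Hessian on $X$.

By Lemma 6.1(b), formula (6.1) and the bound $|a|\le C(|b|+|u|)$, the $\mathfrak k$-block of $\mathbf F$ satisfies
$$D^2_{\zeta\zeta}S(u,u)\ge c|\zeta|^2\big(\lambda|u|^2+|a(u)|^2\big)$$
for large $\lambda$ and small $\delta$. In (I) this term is multiplied by $\delta^{-2}$. Together with $R_X$, it absorbs the $D\Omega$ term when $\lambda$ is large. Thus **(C1) holds on $K$**.

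For a basis $(f_j)$ and vectors $\zeta_j=(\eta_j,\tau_j\partial_t)$ with sum zero, write
$$\mathcal Q[B]=\sum_j(\mathsf H_{\zeta_j}B)(f_j).$$
We next arrange that, locally uniformly on $Y^\circ$,
$$\mathcal Q[B]\ge c\sum_j\Big(|\eta_j|^2\big(1+|a(f_j)|^2\big)+\tau_j^2|b(f_j)|^2\Big).\tag{8.2}$$

On the cap, the Hessians of the coefficients of $s+\Delta$ contribute at least $c\lambda\sum|\eta_j|^2$, by Lemma 7.1(c). Fix $\lambda$ large enough that this also absorbs the negative term of Lemma 6.1(b) on $K$.

On $\operatorname{supp}k_1$ we have $p+|dv_1|=O(\nu)$ and $|\langle x,w\rangle|\le2|b_2|$. The remaining terms of (6.2) are therefore bounded below by
$$-C\lambda\nu\big(|\eta|^2|w|^2+\tau^2b_2^2\big).$$
For small $\nu$ they are absorbed, using Lemma 6.1(b) on $K$ and Lemma 6.1(a) off $K$. The term $k_2$ is symmetric. This proves (8.2) on the cap.

The same argument shows that, on the cap and off $K$,
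$$\mathcal Q[3A+s]+\phi\,\mathcal Q[\Delta]\ge2\mathcal Q[A]\qquad(0\le\phi\le1).\tag{8.3}$$

We fix $\nu$ so small that, in addition, on each $\mathcal T_i'$,
$$\mathcal G_Y\ge c,\qquad(D_{\nabla\ell}B)(w)\ge c|w|^2-C|b|^2.\tag{8.4}$$
The first bound follows from Lemmas 6.3(b) and 7.1(d). For the second, on $\mathcal T_1'$ we have
$$(D_{\nabla\ell}B)(w)=\langle\nabla\ell,\nabla s\rangle|w|^2+O(\nu)a_1^2+O(\lambda)a_2^2,$$
with $|a_1|\le|w|+|a_2|$ and $|a_2|\le2|b_2|$.

### Step 4. Cutting off $\Delta$, and the northern half

Off $K$, Lemmas 6.1(a) and 6.2 give
$$\mathcal Q[A]\ge\frac\nu{3|r|^2}\sum_j\mathcal K(\eta_j).\tag{8.5}$$

We now make $\Delta$ vanish near $\partial Y$. For any $\varepsilon>0$ there is a cutoff $\phi(\rho)$, zero near $0$ and equal to $1$ outside an arbitrarily small interval, with
$$|\rho\phi'|+|\rho^2\phi''|\le\varepsilon.$$
By (8.3), it suffices to bound the terms containing derivatives of the cutoff by $C\varepsilon\mathcal Q[A]$.

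First multiply $\Delta$ by $\phi(|r|)$. Near the south pole $\Delta=\omega E$. The new terms are $O(\varepsilon)|r|^{-2}\sum|\eta_j|^2$, so (8.5) applies.

Next multiply $\Delta$ by $\phi(r_2)$. In the relevant region, $r_1$ is bounded below, $k_2=0$, $q\ge\frac12$ and $p\le Cr_2^2$. Put $h=dr_2(\eta)/r_2$ and $n=\langle x,w\rangle$. We claim that
$$n^2\big(h^2+|\eta|^2+\tau^2\big)\le Cr_2^2\,\mathsf HA(w).\tag{8.6}$$
The terms with $\eta$ and $\tau$ are bounded directly by Lemma 6.1(a). For the term with $h$, there are two cases.

* If $|a_2|\ge p|a_1|$, then $|a_2'|\sin t\le2|\tau a_2|$. Hence $|nh|\le|a_2'-ha_2|+2|\tau a_2|$, and Lemma 6.1(a) applies.
* If $|a_2|<p|a_1|$, then $|n|\le p|\bar w|$. Hence $n^2h^2\le Cr_2^2|\eta|^2|\bar w|^2$, and Lemma 6.1(a) again applies.

The form $\operatorname{Hess}(\phi\omega)-\phi\operatorname{Hess}\omega$ is a combination, with $O(\varepsilon)$ coefficients, of products of two of the forms $h,dr_1,dr_2$. For each such form $l$, the triple $\alpha_j=l(\eta_j)$ satisfies
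$$\|\alpha\|_x\le Cr_2\sqrt{\mathcal Q[A]},\qquad|\alpha|\le Cr_2^{-1}\sqrt{\mathcal Q[A]},$$
by (8.6) and (8.5). Lemma 6.2 gives the required bound for $\omega E$.

By (6.2), the new terms from $k_1xx^T$ are
$$O(\varepsilon)\big((h^2+|\eta|^2)n^2+|\eta||\tau n||w|\big).$$
They are also controlled by (8.5) and (8.6). We treat the edge $r_1=0$ in the same way.

Finally choose $\Phi$ so that $\operatorname{Hess}s\ge-\nu\mathcal K/100$ for $z\ge0$. For $z\le0$ we already have $\operatorname{Hess}s\ge0$. By (8.5), inequality (8.2) now holds throughout $Y^\circ$.

### Step 5. The metric near $\partial Y$

Put $\delta_i=\delta/\sqrt{\nu_i}$ and
$$F_i(r)=\delta_ir+(1-\delta_i)\,r\,(1+r^2/\varepsilon_0^2)^{-1/4}.$$
The second summand uses the profile of [CDZ]. The function $F_i$ is odd, and it is concave for $r\ge0$. It satisfies
$$F_i'(0)=1,\qquad rF_i'/F_i\ge\tfrac12,\qquad F_i\le\delta_ir+\sqrt{\varepsilon_0r}.$$
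Give each copy of $\mathbb R^7$ the smooth, nonnegatively curved metric $dr_i^2+F_i^2g_{S^6}$. Let $(M,g)$ be the hypersurface $r_1^2+r_2^2+\Phi(z)=1$ in the product $\mathbb R\times\mathbb R^7\times\mathbb R^7$.

Write $U_1,U_2$ for the components of $U$ tangent to the two six-spheres. Formula (3.3) remains valid, and
$$\mathrm{II}(U,U)\ge\tfrac\varkappa2\big(|U_1|^2+|U_2|^2\big),\qquad|m(U^\flat)|\le F_1|U_1|+F_2|U_2|.$$
For $\varepsilon_0$ small relative to $\delta$, Lemma 3.2 applies with $f=s/\delta^2$ and $\Lambda=4\delta^2/(\nu\varkappa)$. Indeed, $\operatorname{Hess}_Ms\ge0$ in the south, because $\langle\nabla s,\nabla r_i\rangle\ge0$ there. In the north, $\operatorname{Hess}_Ms\ge-\nu\varkappa\,\mathrm{II}/100$. Thus $g^{-1}+\delta^{-2}sT$ satisfies
$$\kappa\ge\frac12+\sum_i\frac{1-F_i'^2}{F_i^2}|U_i\wedge V_i|^2-\frac{|\nabla s|^2}{4\delta^4}|u\wedge v|^2\tag{8.7}$$
on $\mathrm{II}$-orthonormal pairs. Since $|U_i|,|V_i|\le2$, we have
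$$|u\wedge v|\le8F_1F_2+\sum_iF_i^2|U_i\wedge V_i|.$$

Suppose $\min(r_1,r_2)\le r_*$. After division by $\delta^2$, the term $F_1F_2$ is $O(r_*)$, and so is each $F_i^2$ with $r_i\le r_*$. A term with $r_i>r_*$ costs only $O(1)|U_i\wedge V_i|^2$ in (8.7), whereas $(1-F_i'^2)/F_i^2\ge c/\delta^2$.

We may therefore fix $r_*>0$ so that $\kappa\ge\frac14$ on this region whenever $\delta$, and then $\varepsilon_0$, is small. This requirement depends only on $\nu$ and a bound for $|\nabla s|$. We also require the region to miss $K$ and $\operatorname{supp}\Delta$. Put
$$Y_*=\{r_1,r_2\ge r_*/2\},$$
and call the part of $Y_*$ where $\min(r_1,r_2)\le r_*$ the *collar*.

For $s$ to be smooth on $M$, it must be even in each $r_i$. To arrange this, replace the function $s$ of Lemma 7.1 by
$$s\Big(\sqrt{r_1^2+\varepsilon^2},\sqrt{r_2^2+\varepsilon^2}\Big)$$
for a new, sufficiently small $\varepsilon$. This preserves Lemma 7.1(b) and the gradient bound, which are all that this step uses. On $Y_*$ the change is $C^\infty$-small, so the earlier inequalities persist there.

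Over $Y^\circ$, the same estimates hold with $F_i=\delta_ir_i$. The cometric is then exactly (5.2) with $v_i=v_i^0$ and $\Delta=0$. This has two consequences.

* **(C1) holds off $K$.** For those pairs $u\wedge v=0$ in (8.7), and $\kappa$ does not depend on $\Delta$.
* **On the collar, $\mathcal G_Y>0$ wherever $\mathcal G_t=0$.** This follows from (5.4) with $\xi=\eta=0$.

### Step 6. Removing the remaining zeros of $\mathcal G_t$

Choose a cutoff $\chi$ on $Y\times[0,1]$, supported over the interior of $Y_*$ and away from $\mathcal T_1\cup\mathcal T_2$. Require $\chi=1$ on
$$\{r_1,r_2\ge r_*\}\setminus(\mathcal T_1'\cup\mathcal T_2').$$
Choose $\psi\ge0$ with compact support in $(0,\pi)$ and $\psi'(\pi/2)\ne0$. Add $\varepsilon_1\chi\psi(t)$ to $\omega$.

On $\operatorname{supp}\chi$, the function $p$ stays away from $0$ and $1$. By Lemma 6.2, the right side of (8.2) is positive definite in the $\zeta_j$ there. Hence (8.2) survives for small $\varepsilon_1>0$. So do the inequalities $\mathcal G_Y>0$ established on the $\mathcal T_i'$ and on the compact zero set of $\mathcal G_t$ over the collar.

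By Lemma 6.3, over all of $Y_*$ we now have
$$\mathcal G_t\ge0,\qquad\text{and}\qquad\mathcal G_Y>0\ \text{ wherever }\mathcal G_t=0.\tag{8.8}$$

At $\theta=0,1$ there is no twisting, $k_i=0$ and $v_i=v_i^0$. Extend the family beyond each end in two stages. First scale $s$ and the original $\omega$ simultaneously to zero. Then scale the $\varepsilon_1$-term to zero.

The estimates of Steps 4 and 5 are uniform during the first stage. During the second, $s=0$, so (8.7) gives $\mathcal G_Y>0$ on the entire unperturbed zero set of $\mathcal G_t$. Thus one small $\varepsilon_1$ gives (8.2) and (8.8) for the whole extended family.

### Step 7. The choice of $\delta$, $\varepsilon_0$ and $N$

**Condition (C3)** holds on $Y_*$ for small $\delta$. On the $\mathcal T_i'$ it follows from $\mathcal G_t\ge0$ and $\mathcal G_Y>0$. Elsewhere, Lemma 6.3(a) handles a fixed neighbourhood of $t=0,\pi$. On the remaining compact set of points and eigenbases, it follows from (8.8).

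**Condition (C2)** follows from (8.2) and (6.1). Near the $\mathcal T_i$, use the second inequality of (8.4). Away from them, $|b|\ge c|a|$ and $|(D_{\nabla\ell}B)(f_j)|\le C(1+|a(f_j)|^2)$. By Lemma 6.2, the $\delta^2$-term of (6.1) is then absorbed for small $\delta$.

Fix such a $\delta$. Proposition 5.3 gives $\kappa>0$ over $Y_*$.

As $\varepsilon_0\to0$, the functions $F_i^{-2}$ converge smoothly to $\delta^{-2}v_i^0$ on the collar. Interpolate between these coefficients across the collar, and use $g^{-1}+\delta^{-2}sT$ outside $Y_*$. By Step 5 and the openness in Lemma 3.1, for small $\varepsilon_0$ we obtain a smooth compact family with $\kappa>0$ everywhere. For one large $N$, every member of its Cheeger deformation is positively curved.

At each end of the family, the metric is a Cheeger deformation of the strictly convex hypersurface $(M,g)$. Let $N\to0$, then $\delta_i\to1$, and then $\Phi\to z^2$, identifying the hypersurfaces radially. This joins it to the round metric through positively curved metrics.

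We have constructed a bundle over an interval with positively curved fibres and round ends. By Section 2, the manifold $\Sigma$ obtained by capping its ends belongs to $\Theta_{15}^+$.

## 9. Identification of $\Sigma$

Write points of $S^{15}\subset\mathbb R^8\times\mathbb R^8$ as $(x_0,\mathbf x;y_0,\mathbf y)$, with $\mathbf x,\mathbf y\in\mathbb R^7$. The smooth map $\pi=(x_0,y_0,|\mathbf x|^2)$ identifies the orbit space of $O(7)\times O(7)$ with
$$\mathcal B=\{(x_0,y_0,w):0\le w\le1-x_0^2-y_0^2\}\subset\mathbb R^3.$$
The manifold $\Sigma$ is obtained from $S^{15}$ by the twisting of Step 2 along a Hopf link in the interior of $\mathcal B$. Explicitly, $\pi^{-1}(\operatorname{int}\mathcal T_i)$ is glued to the complement of $\pi^{-1}(L_i)$ by the $i$-th circle action, with angle equal to the meridian angle.

The action (8.1) is smooth wherever $\mathbf x\ne0$, and the other action is smooth wherever $\mathbf y\ne0$. The construction therefore makes sense for any link in $\mathbb R^3$ with
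$$L_1\subset\{w>0\},\qquad L_2\subset\{w<1-x_0^2-y_0^2\}.$$
An isotopy through such links gives a smooth bundle of closed manifolds, so it does not change the diffeomorphism type.

Consider the arcs
$$\{x_0=0,\ |\mathbf x|^2=\tfrac14\},\qquad\{y_0=0,\ |\mathbf y|^2=\tfrac14\}$$
in $\mathcal B$. Close the first above $\mathcal B$ in the plane $x_0=0$, and the second below $\mathcal B$ in the plane $y_0=0$. The two curves meet the $w$-axis in alternating order. Pulling the closing arcs slightly inside $\mathcal B$ gives a Hopf link in its interior. We may therefore use these two curves as $L_1,L_2$, with some choice of orientations.

Split $S^{15}=(D^8\times S^7)\cup(S^7\times D^8)$ along $x_0^2+|\mathbf x|^2=\frac12$. The first twist takes place in the first half. It turns that half into a linear $S^7$-bundle over $D^8$.

The meridian angle is a circle-valued function on the half-disk of pairs $(x_0,|\mathbf x|)$, punctured at $(0,\frac12)$. We can choose it to vanish near the axis $\mathbf x=0$. It then winds once along the semicircle. Trivializing the bundle over $D^8$ therefore changes the boundary identification by
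$$\Big(\cos\frac\vartheta2,\ x\sin\frac\vartheta2\Big)\longmapsto\exp(\pm\vartheta\,x\times)\in SO(7),\qquad0\le\vartheta\le2\pi.$$
This is conjugation by the unit octonion on the left, or its inverse. The second twist has the same effect on the other half.

Thus $\Sigma$ bounds the plumbing $W$ of two disk bundles over $S^8$, each clutched by octonionic conjugation or its inverse. By (T2), the intersection form of $W$ is hyperbolic, and
$$p_2^2[W]=\pm2\cdot12^2=\pm288.$$
By (T1),
$$\mu(\Sigma)=\pm\frac{288}{2340864}=\pm\frac1{8128}.$$
This proves Theorem C.

By Proposition 4.1 and (T3), the subgroup $\Theta_{15}^+$ also contains a nonzero element with $\mu=0$. Its order is therefore at least $2\cdot8128=|\Theta_{15}|$. Theorem B now gives Theorem A. ∎
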